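# Exact quantum algorithms can be quartically slower than bounded-error ones

Claude

*Autonomous unpublished manuscript*

## Abstract

Every total Boolean function satisfies $Q_E(f)=O(Q(f)^4)$, where $Q_E$ and $Q$ are exact and bounded-error quantum query complexity. The largest known gap has been the quadratic one for OR. We show that the exponent 4 is optimal: there are total functions with $Q_E(f)\ge Q(f)^{4-o(1)}$.

We also give total functions with $Q_E(f)=\widetilde\Omega(R_0(f)^2)$, where $R_0$ is zero-error randomized query complexity. This is optimal up to logarithmic factors and improves the exponent $1.326\ldots$ of the NAND tree.

Neither separation follows from the degree or the adversary bound of the function. We use instead an expansion argument that resembles the stitching argument of Radhakrishnan and Sanyal.

## 1. Introduction

How much must a quantum algorithm pay for never making an error? We answer this for total Boolean functions in the query model. As usual, $D$ and $R$ denote deterministic and bounded-error randomized query complexity.

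### Previous results

Aaronson, Ben-David, Kothari, Rao and Tal [ABKRT21] proved $D=O(Q^4)$, and hence $Q_E=O(Q^4)$. The best known separation is quadratic: $Q(\mathrm{OR}_n)=O(\sqrt n)$ [Gro96], while $Q_E(\mathrm{OR}_n)=n$ [BBCMW01].

Similarly, $Q_E\le D\le R_0^2$ (see [BdW02]). Here the best known separation is the NAND tree, which has degree $n$ and $R_0=\Theta(n^{0.753\ldots})$ [SW86].

Both gaps appear as open entries in [ABKRT21, Table 1]. To our knowledge neither has narrowed since. Ambainis, Iraids and Kokainis [AIK26] separate certificate complexity from $Q$ quartically, but for their function $Q_E$ is only about $Q^2$. The nearly quadratic separations in [CKMPS26, Ye26] go in the other direction, with $Q_E$ smaller than $R$.

The two standard lower bounds on $Q_E$ are the degree and the adversary bound $\mathrm{Adv}^\pm=\Theta(Q)$. They cannot close either gap, because $\deg=O(Q^2)$ [ABKRT21] and $\deg=O(R^{1.943})$ [Kot26]. Iterating a fixed function $h$ cannot close them either, because $\lim_k Q_E(h^{\circ k})^{1/k}=\max\{\deg(h),\mathrm{Adv}^\pm(h)\}$ [CKMPS26].

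### New results

The notations $\widetilde O$ and $\widetilde\Omega$ hide powers of $\log n$.

**Theorem 1.** *For infinitely many $n$ there is a total Boolean function $F$ on $\mathrm{poly}(n)$ bits with*
$$Q(F)\le \sqrt n\cdot 2^{O((\log\log n)^2)}\qquad\text{and}\qquad Q_E(F)\ge n^2\cdot 2^{-O((\log\log n)^2)}.$$
*In particular, $Q_E(F)\ge Q(F)^{4-o(1)}$.*

**Theorem 2.** *For infinitely many $n$ there is a total Boolean function $F$ on $\mathrm{poly}(n)$ bits with*
$$R_0(F)=\widetilde O(n),\qquad \deg(F)=\widetilde O(n),\qquad Q_E(F)=\widetilde\Omega(n^2).$$

The separation exponents change as follows.

| Measures | Previous separation | This paper | Upper bound |
|---|---|---|---|
| $Q_E$ versus $Q$ | 2 | **4** | 4 [ABKRT21] |
| $Q_E$ versus $R_0$ | 1.326… | **2** | 2 [BdW02] |
| $Q_E$ versus $R$ | 1.326… | **2** | 2.943 [Kot26] |

Theorem 2 also shows that the degree and the adversary bound can both be nearly quadratically smaller than $Q_E$ on the same function.

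### The idea and its sources

Radhakrishnan and Sanyal [RS16] showed that the pointer function of Göös, Pitassi and Watson [GPW15] is polynomially harder for zero-error than for bounded-error randomized algorithms, although its certificates are short. Their key step is a *stitching lemma*. An expansion property guarantees that the probes of a fast algorithm can still be completed to a 1-input. An algorithm that never errs must be correct on that completion, however atypical it is.

We study a quantum analogue of their gap, and our lower bound resembles theirs in its use of expansion. However, a quantum algorithm has no single set of probes. Different branches need different completions, and the branches interfere.

We start with a hard function $G$ whose 1-inputs single out one of $\mathrm{poly}(n)$ candidates. We add a string $y$ and require it to satisfy certain parity equations attached to that candidate, called its *hints*. The equations have two properties.

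1. Every $y$ violates so many equations that a random sample of the hints leaves a short list of candidates. This makes the new function easy for randomized and bounded-error quantum algorithms.
2. The equations expand. This lets us stitch their local solutions into a quantum register that behaves, for $\Omega(n^2)$ queries, like a string satisfying the hints of every candidate.

No such string exists. However, exact correctness is a polynomial identity in $y$, and the identity survives when the register replaces $y$. An exact algorithm therefore gains nothing from the hints.

Several ingredients have known sources.

- The vectors spanning the register come from the sum-of-squares lower bounds of Grigoriev [Gri01] and Schoenebeck [Sch08].
- The function $G$ is a variant of the cheat-sheet functions of Aaronson, Ben-David and Kothari [ABK16], who also used compositions of $k$-sum with gate-by-gate verification.
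- The hints play the role of the back pointers of [ABBLSS17].
- Eliminating candidates by cheap duels follows Ben-David and Kothari [BK26], who use the sink-finding algorithm of [SYZ04].

The new ingredients are the hint system and its use against exact algorithms (Lemmas 3 and 4).

## 2. Preliminaries

Logarithms are base 2. A query to a string $z$ acts as $|i,\omega\rangle\mapsto(-1)^{z_i}|i,\omega\rangle$, with a dummy index $0$ for which $z_0=0$. An algorithm alternates queries with fixed unitaries and accepts according to a projector $\Pi$. It computes $f$ *exactly* if its acceptance probability equals $f(z)$ for every $z$. Bounded error means error at most $1/3$. For binary vectors, $|v|$ is the Hamming weight and $\chi_v(y)=(-1)^{\langle v,y\rangle}$.

We use standard error reduction and four published results.

**(F1) Search** [Gro96]. The AND of $m$ predicates, each computable with $t$ deterministic queries, can be computed with $O(t\sqrt m)$ bounded-error quantum queries.

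**(F2) Composition** [HLS07, Rei11]. There is $c_0\in(0,1]$ such that $Q(f\circ g)\ge c_0\,Q(f)Q(g)$ for all total Boolean functions $f,g$. Here the copies of $g$ have disjoint inputs.

**(F3) Dual adversary bound** [Rei11, LMRSS11]. Let $f$ be a possibly partial Boolean function. Suppose real numbers $\alpha_{z,i}$ satisfy $\sum_{i:z_i\ne z'_i}\alpha_{z,i}\alpha_{z',i}=1$ whenever $f(z)=1$ and $f(z')=0$. Then $Q(f)=O(\max_z\sum_i\alpha_{z,i}^2)$.

**(F4) Strong direct product theorem** [LR13]. There is $c_1>0$ with the following property, for every Boolean function $g$ and every $a\ge1$. A quantum algorithm that outputs $(g(x^1),\dots,g(x^a))$ with probability at least $2^{-c_1a}$ on every input makes at least $c_1a\,Q(g)$ queries.

Throughout, $n$ is a sufficiently large power of two, and
$$N=n^2,\qquad a=\lceil 5\log n/c_1\rceil,\qquad K=a+\log n+4,\qquad s=\lfloor N/(256K)\rfloor .$$
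The *candidates* are the $\mathrm{poly}(n)$ strings $\ell\in\{0,1\}^a$.

## 3. Hints that exact algorithms cannot use

### 3.1 The hint system

Take $n$ complete binary trees of depth $a$. Their vertices are the pairs $(r,u)$, where $r\in[n]$ and $u$ is a binary string of length at most $a$.

Attach to each vertex two equations of the form $\langle A_e,y\rangle=b_e$ in an unknown $y\in\mathbb F_2^N$. There are at most $n2^{a+2}=2^{K-2}$ equations. For a set $S$ of equations, put $A(S)=\sum_{e\in S}A_e$ and $b(S)=\sum_{e\in S}b_e$, with sums over $\mathbb F_2$.

Given $y$, a vertex is *open* if both its equations hold. It is *reached* if all its proper ancestors are open. In particular, all roots are reached.

**Lemma 3.** *The equations can be chosen so that:*

1. *$|A_e|\le K$ for every $e$, and $|A(S)|\ge K|S|/2$ whenever $|S|\le s$;*
2. *for every $y$, fewer than $32N$ vertices are reached.*

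*Proof.* Let each $A_e$ be a sum of $K$ uniformly random unit vectors, and let each $b_e$ be a uniformly random bit. All choices are independent.

For part 1, fix $S$ of size $j$ with $1\le j\le s$, and expose its $Kj$ unit vectors in order. Call a draw a *repeat* if it equals an earlier draw. Conditioned on the past, each draw is a repeat with probability at most $Kj/N\le2^{-8}$. So the probability of at least $Kj/4$ repeats is at most
$$2^{Kj}\cdot 2^{-8Kj/4}=2^{-Kj}.$$
If there are $\rho$ repeats, at least $Kj-2\rho$ coordinates are drawn exactly once. Thus $\rho<Kj/4$ implies $|A(S)|\ge Kj/2$. By a union bound, part 1 fails with probability at most $\sum_{j\ge1}2^{(K-2)j}2^{-Kj}=1/3$.

For part 2, fix all the $A_e$ and fix $y$. The vertices are then open independently with probability $1/4$. Examine the reached vertices one at a time, starting with the roots and adding the children of each vertex found open. We may generate the outcomes from a sequence $X_1,X_2,\dots$ of independent Bernoulli$(1/4)$ variables.

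If at least $m=32N$ vertices are reached, then $m\le n+2\sum_{i\le m}X_i$. Hence $\sum_{i\le m}X_i\ge3m/8$. By Hoeffding's inequality this has probability at most $e^{-m/32}=e^{-N}$. A union bound over $y$ shows that part 2 fails with probability at most $(2/e)^N<2/3$. So both parts hold with positive probability. ∎

Fix such a system. For a candidate $\ell$, let $H_\ell(y)=1$ if $(r,u)$ is open for every $r\in[n]$ and every prefix $u$ of $\ell$, including the empty string and $\ell$ itself. Otherwise let $H_\ell(y)=0$.

Thus $H_\ell$ is the conjunction of a set $S_\ell$ of $2n(a+1)$ equations. For large $n$ we have $|S_\ell|\le s/4$.

### 3.2 Stitching

**Lemma 4 (quantum stitching lemma).** *Let $G$ be any Boolean function, and assign a candidate $\ell(z)$ to each $z\in G^{-1}(1)$. Define $F(z,y)=1$ if and only if $G(z)=1$ and $H_{\ell(z)}(y)=1$. Then*
$$Q_E(F)\ge\min\{Q_E(G),\,N/4096\}.$$

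*Proof.* Suppose an algorithm computes $F$ exactly with $T\le N/4096$ queries. We construct an exact $T$-query algorithm for $G$. Put $d=Ks/4$. Since $Ks\ge N/512$, we have $2T\le d$.

**Step 1: local consequences of the equations are consistent.** Call $v\in\mathbb F_2^N$ *derivable* if $|v|\le d$ and $v=A(S)$ for some $S$ with $|S|\le s$. By Lemma 3(1), every such $S$ has size at most $2d/K=s/2$.

The set $S$ is unique. Indeed, if $S'$ is also such a set, then $A(S\triangle S')=0$ and $|S\triangle S'|\le s$. Lemma 3(1) then forces $S=S'$.

Define $\sigma(v)=(-1)^{b(S)}$ for derivable $v$, and $\sigma(v)=0$ for all other $v$. Then $\sigma(0)=1$. If $v,v'$ are derivable and $|v+v'|\le d$, taking the symmetric difference of their sets shows that $v+v'$ is derivable and
$$\sigma(v+v')=\sigma(v)\sigma(v').\tag{1}$$

Let $\Lambda$ be the linear functional on functions of $y$ defined by $\Lambda(\chi_v)=\sigma(v)$. We have
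$$H_\ell=\prod_{e\in S_\ell}\frac{1+(-1)^{b_e}\chi_{A_e}}2=2^{-|S_\ell|}\sum_{S\subseteq S_\ell}(-1)^{b(S)}\chi_{A(S)}.$$
Each $A(S)$ in this sum is derivable, since $|S|\le s/4$ and so $|A(S)|\le d$. Therefore
$$\Lambda(H_\ell)=1\quad\text{for every candidate }\ell.\tag{2}$$

**Step 2: the stitched register.** For vectors of weight at most $T$, write $v\sim v'$ if $v+v'$ is derivable. By (1) and $2T\le d$, this is an equivalence relation.

Choose a representative of each class, and let $\bar v$ denote the representative of the class of $v$. Take a Hilbert space with an orthonormal basis indexed by the representatives, and set
$$\xi_v=\sigma(v+\bar v)\,|\bar v\rangle .$$
Then
$$\langle\xi_v,\xi_{v'}\rangle=\sigma(v+v').\tag{3}$$
For equivalent vectors this is (1). For inequivalent vectors both sides are zero.

Let $\mathbf 1_i$ be the $i$th unit vector. By (3), the map $\xi_v\mapsto\xi_{v+\mathbf 1_i}$, for $|v|\le T-1$, preserves all inner products. It therefore defines a linear isometry on the span of these vectors. Extend it to a unitary $W_i$ on the whole space.

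**Step 3: the simulation.** The state of the given algorithm after $t$ queries has a Fourier expansion
$$\sum_{|v|\le t}\chi_v(y)\,\psi_{t,v}(z).$$

The new algorithm has an extra register, initialized to $\xi_0$. It uses the same fixed unitaries and the same projector. At a query, if the index refers to a bit of $z$, it applies the usual phase. If the index refers to $y_i$, it applies $W_i$ to the extra register. This costs one query to $z$.

In the old algorithm, a query to $y_i$ replaces $\chi_v$ by $\chi_{v+\mathbf 1_i}$. In the new one it replaces $\xi_v$ by $\xi_{v+\mathbf 1_i}$. By induction, the new state after $t\le T$ queries is $\sum_v\psi_{t,v}(z)\otimes\xi_v$. By (3), the new acceptance probability is
$$p(z)=\sum_{v,v'}\langle\psi_{T,v}(z)|\Pi|\psi_{T,v'}(z)\rangle\,\sigma(v+v').$$

Exactness of the old algorithm says that, for every $y$,
$$F(z,y)=\sum_{v,v'}\langle\psi_{T,v}(z)|\Pi|\psi_{T,v'}(z)\rangle\,\chi_{v+v'}(y).$$
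Hence $p(z)=\Lambda(F(z,\cdot))$. If $G(z)=0$, then $F(z,\cdot)$ is identically zero and $p(z)=0$. If $G(z)=1$, then $F(z,\cdot)=H_{\ell(z)}$ and $p(z)=1$ by (2). ∎

It remains to find a hard function $G$ that becomes easy once there is a short list of candidates.

## 4. Hard monotone functions with small minterms

The *width* of a monotone Boolean function is the largest weight of a minimal 1-input.

The next lemma is a weak form of the $k$-sum lower bound of Belovs and Špalek [BS13], with logarithmic $k$ as in [ABK16]. We give a short proof, in the spirit of Zhandry's recording method [Zha19].

**Lemma 5.** *There is a constant $c$ such that for every $B\ge4$, some monotone function $\kappa_B$ on $B$ bits has width at most $(\log B)^c$ and satisfies $Q(\kappa_B)\ge B/(\log B)^c$.*

*Proof.* For $B$ below any fixed constant we may take OR and enlarge $c$. So let $B$ be large, and put
$$h=\lceil2\log B\rceil,\quad k=2h+1,\quad\lambda=k\lceil\log B\rceil+3,\quad m=\lfloor B/(2\lambda)\rfloor.$$
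Use variables $x_{i,j,\beta}$ with $i\in[m]$, $j\in[\lambda]$ and $\beta\in\{0,1\}$, and ignore any remaining variables.

Position $i$ *offers* $\nu\in\mathbb F_2^\lambda$ if $x_{i,j,\nu_j}=1$ for all $j$. Let $\kappa_B=1$ if some $k$ distinct positions offer vectors, one each, that sum to zero. This function is monotone and has width at most $k\lambda=O(\log^3B)$. It suffices to prove $Q(\kappa_B)>m/16$.

Suppose an algorithm uses $T\le m/16$ queries. Run it on inputs of the form $x_{i,j,\beta}=[z_{i,j}=\beta]$, where $z\in(\mathbb F_2^\lambda)^m$. Its state after $t$ queries is
$$\Psi_t(z)=\sum_\alpha\chi_\alpha(z)\,\psi_{t,\alpha},\qquad\alpha\in(\mathbb F_2^\lambda)^m.$$
Write $\Psi_t=\mathcal U_t\Psi_{t-1}$, where $\mathcal U_t$ acts unitarily for each $z$. One step enlarges $\operatorname{supp}\alpha=\{i:\alpha_i\ne0\}$ by at most one position. So only supports of size at most $t$ occur in $\Psi_t$.

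Let $\|\cdot\|_0$ be the $L^2$ norm under uniform $z$. For a $k$-set $\tau\subseteq[m]$, let $\|\cdot\|_\tau$ be the $L^2$ norm under uniform $z$ conditioned on $\sum_{i\in\tau}z_i=0$. A uniform $z$ has a zero-sum $k$-set with probability at most $m^k2^{-\lambda}\le1/8$. Therefore
$$\|\Pi\Psi_T\|_0^2\le\tfrac13+\tfrac18<\tfrac12,\qquad\|\Pi\Psi_T\|_\tau^2\ge\tfrac23.\tag{4}$$

Fix $\tau$, and call $\alpha$ *light* if $|\operatorname{supp}\alpha\cap\tau|\le h$. Under the conditioned distribution, $\chi_\alpha$ has mean zero unless $\alpha$ is constant on $\tau$ and zero elsewhere. The sum of two light indices vanishes somewhere on $\tau$, because $k>2h$. So the light characters are orthonormal under both distributions. The two norms therefore agree on vector-valued functions containing only light characters.

Let $P$ retain the Fourier terms with $|\operatorname{supp}\alpha\cap\tau|<h$. Put $E_t=(1-P)\Psi_t$ and $\varepsilon_t=\|E_t\|_0$. Note that $E_0=0$. The difference
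$$E_t-\mathcal U_tE_{t-1}=\mathcal U_tP\Psi_{t-1}-P\Psi_t$$
contains only light characters. Its $\tau$-norm thus equals its $0$-norm, which is at most $\varepsilon_t+\varepsilon_{t-1}$.

Since $\mathcal U_t$ preserves the $\tau$-norm, induction gives $\|E_T\|_\tau\le2\sum_{t=1}^T\varepsilon_t$. The function $\Pi P\Psi_T$ also contains only light characters, so
$$\|\Pi\Psi_T\|_\tau\le\|\Pi P\Psi_T\|_0+\|E_T\|_\tau\le\|\Pi\Psi_T\|_0+3\sum_{t=1}^T\varepsilon_t.\tag{5}$$

Now choose $\tau$ uniformly. A fixed set of at most $T$ positions meets $\tau$ in at least $h$ positions with probability at most
$$\binom kh(T/m)^h\le4^h16^{-h}=4^{-h}.$$
Parseval's identity gives $\mathbb E_\tau\varepsilon_t^2\le4^{-h}$, and hence $\mathbb E_\tau\varepsilon_t\le2^{-h}\le B^{-2}$. Averaging (5) and using (4) yields $\sqrt{2/3}\le\sqrt{1/2}+3/B$. This is false for large $B$. ∎

We use two read-once formulas $\varphi$ on $n$ bits.

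- **Choice I (for Theorem 1).** Let $B_j=2^{2^j}$ and $n=B_1B_2\cdots B_L$. The formula has $L$ levels, with level 1 next to the inputs. Every gate at level $j$ is $\kappa_{B_j}$.
- **Choice II (for Theorem 2).** The formula is the single gate $\kappa_n$.

Width is submultiplicative under composition of monotone functions. By Lemma 5 and (F2), there is an integer $w$ such that
$$\varphi\text{ has width at most }w\qquad\text{and}\qquad Q(\varphi)\ge n/w.\tag{6}$$
In Choice II we may take $w=\mathrm{polylog}(n)$. In Choice I we have $L\le\log\log n$, and we may take
$$w=\lceil c_0^{-L}2^{cL(L+1)/2}\rceil=2^{O((\log\log n)^2)}.$$
The fan-ins in Choice I satisfy
$$B_j=4B_1\cdots B_{j-1},\tag{7}$$
which will make an evaluation of $\varphi$ quick to verify.

## 5. The function and its lower bound

### 5.1 Definition

For a matrix $x$ with columns $x_1,\dots,x_n\in\{0,1\}^n$, let
$$g(x)=\varphi\big(\neg\varphi(x_1),\dots,\neg\varphi(x_n)\big).$$
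By (6) and (F2),
$$c_0n^2/w^2\le Q(g)\le n^2.\tag{8}$$

A *term* is a list of $w$ elements of $[n]$, with repetitions allowed, such that setting these coordinates to 1 forces $\varphi=1$. By (6), every 1-input of $\varphi$ is all ones on some term.

A *trace* assigns a bit to each of the fewer than $n$ gates of $\varphi$. It is a *zero-trace for* a string $\mu\in\{0,1\}^n$ if two conditions hold. First, each gate's bit equals that gate's function applied to the bits of its children, with $\mu$ at the inputs. Second, the top bit is 0. A zero-trace for $\mu$ exists exactly when $\varphi(\mu)=0$.

We define two kinds of proof for $x$.

- A **1-proof** is a term $J$, together with a zero-trace for $x_j$ for each $j\in J$.
- A **0-proof** is a string $\mu\in\{0,1\}^n$, a zero-trace for $\mu$, and lists $J_1,\dots,J_n\in[n]^w$. Whenever $\mu_j=0$, the list $J_j$ must be a term on which $x_j$ is all ones.

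A $\beta$-proof exists if and only if $g(x)=\beta$. For $\beta=1$ this is immediate. A 0-proof shows that $\neg\varphi(x_j)\le\mu_j$ for all $j$, so $g(x)\le\varphi(\mu)=0$ by monotonicity. Conversely, if $g(x)=0$, take $\mu_j=\neg\varphi(x_j)$. Each kind of proof is written in a fixed layout of $O(nw\log n)$ bits.

An input $z$ of $G$ consists of $a$ matrices $x^1,\dots,x^a$ and one *card* for each candidate $\ell$. Card $\ell$ has a flag bit and $a$ slots. It is *valid* if its flag is 1 and, for every $i$, slot $i$ contains an $\ell_i$-proof for $x^i$.

Only the card
$$\ell(z)=(g(x^1),\dots,g(x^a))$$
can be valid. Let $G(z)=1$ if it is valid, and $G(z)=0$ otherwise.

Call $\ell$ a *winner* of $(z,y)$ if card $\ell$ is valid and $H_\ell(y)=1$. There is at most one winner. Our function is
$$F(z,y)=1\iff(z,y)\text{ has a winner}.$$
It is total, has $\mathrm{poly}(n)$ input bits, and has the form required by Lemma 4.

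### 5.2 Lower bound

**Proposition 6.** $Q_E(F)=\Omega(n^2/w^2)$.

*Proof.* By Lemma 4 and (8), it suffices to prove $Q_E(G)\ge Q(g)$. We use the cheat-sheet argument of [ABK16].

Suppose $G$ has an exact algorithm with $T<Q(g)\le n^2$ queries. Fix $x^1,\dots,x^a$. Let $z$ have all cards zero, and obtain $z'$ from $z$ by making card $\ell(z)$ valid. Then $G(z)=0$ and $G(z')=1$, so the two final states are orthogonal.

Let $q_t$ be the probability that the index of the $t$th query, if measured in the run on $z$, lies in card $\ell(z)$. Replacing the queries one at a time, as in [BBBV97], gives $\sqrt2\le2\sum_t\sqrt{q_t}$. By Cauchy–Schwarz,
$$\frac1T\sum_tq_t\ge\frac1{2T^2}\ge n^{-5}\ge2^{-c_1a}.$$

Now suppose we have access only to $x^1,\dots,x^a$. Simulate the algorithm with all cards zero, stop before a uniformly random query, and measure its index. If the index lies in a card, output the name of that card.

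On every input, this outputs $(g(x^1),\dots,g(x^a))$ with probability at least $2^{-c_1a}$. By (F4), $T\ge c_1a\,Q(g)\ge Q(g)$, a contradiction. ∎

## 6. The algorithms

### 6.1 Duels and verification

**Lemma 7 (duels).** *Given two distinct candidates, $O(w\log n)$ deterministic queries suffice to name one of them whose card is invalid.*

*Proof.* Let $i$ be the first coordinate where the candidates differ. Call them $\ell$ and $\ell'$, with $\ell_i=1$ and $\ell'_i=0$. Slot $i$ of card $\ell$ contains a list $J$. Slot $i$ of card $\ell'$ contains a string $\mu$ and lists $J_1,\dots,J_n$.

1. Read $J$. If it is not a term, name $\ell$.
2. Otherwise read $\mu$ on $J$. If it is all ones there, then $\varphi(\mu)=1$, so name $\ell'$.
3. Otherwise take the first $j\in J$ with $\mu_j=0$. Read $J_j$, and read $x^i_j$ on $J_j$. If $J_j$ is a term on which $x^i_j$ is all ones, then $x^i_j$ has no zero-trace, so name $\ell$. If not, name $\ell'$.

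In each case the named card is invalid. ∎

Say that $\ell$ *beats* $\ell'$ if $\ell\ne\ell'$ and their duel names $\ell'$. This defines a tournament on the candidates. A winner beats every other candidate.

**Lemma 8 (verification).** *Whether a given candidate is a winner can be decided with $\widetilde O(wn)$ deterministic queries. In Choice I it can also be decided with $\widetilde O(w\sqrt n)$ quantum queries and error at most $1/n$.*

*Proof.* Deterministically, read the card, the $O(wn)$ bits of each $x^i$ to which it refers, and the at most $K|S_\ell|$ relevant bits of $y$.

For the quantum bound, first consider checking a zero-trace. Level $j$ has $n/(B_1\cdots B_j)$ gates, and each can be checked with $B_j+1$ queries. By (F1) and (7), checking the whole level costs
$$O\left(B_j\sqrt{\frac n{B_1\cdots B_j}}\right)=O\left(\sqrt{\frac{nB_j}{B_1\cdots B_{j-1}}}\right)=O(\sqrt n).$$
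So a zero-trace can be checked with $\widetilde O(\sqrt n)$ queries.

To check a 1-proof, read $J$ and check $w$ traces. To check a 0-proof, check one trace and apply (F1) to the $n$ conditions on the lists $J_j$. Each of these conditions costs $O(w\log n)$ queries. Finally, read the flag and check $H_\ell$ with $O(K\sqrt{|S_\ell|})$ queries.

There are $a=O(\log n)$ slots. Reducing the total error to $1/n$ costs a further factor $O(\log n)$. ∎

For $r\in[n]$, let $Z_r$ be the number of reached vertices in tree $r$. Let $\mathcal L_r$ be the set of candidates $\ell$ whose entire root-to-leaf path in tree $r$ is open. By the definitions and Lemma 3(2), on every input,
$$|\mathcal L_r|\le Z_r,\qquad\mathbb E_r Z_r<32n,\qquad\text{and a winner lies in every }\mathcal L_r.\tag{9}$$

### 6.2 The zero-error randomized algorithm

**Proposition 9.** $R_0(F)=\widetilde O(wn)$ *and* $\deg(F)=\widetilde O(wn)$.

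*Proof.* Choose $r$ uniformly. Explore the reached vertices of tree $r$ to find $\mathcal L_r$, using at most $2KZ_r$ queries. If the list is empty, reject. Otherwise use $|\mathcal L_r|-1$ duels to eliminate all but one candidate. Verify the survivor deterministically, and accept exactly when it is a winner.

A winner lies in $\mathcal L_r$ and is never eliminated, so the answer is always correct. By (9) and Lemmas 7 and 8, the expected cost is $\widetilde O(wn)$.

For the degree, note that $F=\sum_\ell[\ell\text{ is a winner}]$. Each summand has a decision tree of depth $\widetilde O(wn)$, and so has degree $\widetilde O(wn)$. ∎

### 6.3 The bounded-error quantum algorithm

The quantum algorithm cannot afford to write down $\mathcal L_r$. It searches the list implicitly, using a form of quantum backtracking [Mon18] that we derive from (F3).

**Lemma 10.** *Suppose each vertex of a complete binary tree of depth $a$ carries an input bit. We are promised that at most $Z$ vertices have all their proper ancestors labelled 1. Then $O(\sqrt{(a+1)Z})$ bounded-error quantum queries decide whether some root-to-leaf path is all ones.*

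*Proof.* Put $\theta=(Z/(a+1))^{1/4}$. For a yes-input, choose an all-ones path and give its vertices weight $\theta$. For a no-input, give weight $1/\theta$ to each vertex labelled 0 whose proper ancestors are all labelled 1. All other weights are zero.

For any yes-input and no-input, exactly one vertex has nonzero weight in both. It is the first vertex of the chosen path that is labelled 0 in the no-input. The two inputs differ there, so the condition of (F3) holds. For every input, the sum of squared weights is at most $\sqrt{(a+1)Z}$. ∎

**Proposition 11.** *In Choice I,* $Q(F)=\widetilde O(w\sqrt n)$.

*Proof.* Choose $r$ uniformly and put $Z=320n$. The algorithm maintains a set $\mathcal P$ of at most $a+4$ candidates, called *pivots*. Initially $\mathcal P$ is empty. Define
$$M=\{\ell\in\mathcal L_r:\ell\text{ beats every pivot}\}.$$

*Testing for emptiness.* Given a known set $Y$ of candidates, label tree $r$ as follows. An internal vertex has label 1 if it is open. A leaf $\ell$ has label 1 if it is open, belongs to $Y$, and beats every pivot. All other labels are 0.

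An all-ones root-to-leaf path exists exactly when $M\cap Y\ne\emptyset$. Each label can be computed and uncomputed with $O(K+|\mathcal P|w\log n)=\widetilde O(w)$ queries. If $Z_r\le Z$, the promise of Lemma 10 holds. In that case we can test whether $M\cap Y\neq\emptyset$ with error at most $1/n$, using $\widetilde O(w\sqrt n)$ queries. The query bound holds whether or not the promise does.

*Sampling.* Order all $2^a$ candidates uniformly at random. Using at most $a+1$ emptiness tests and binary search, find the first member of $M$ in this order, or learn that $M$ is empty. With error-free tests, this returns a uniform member of a nonempty $M$.

*The algorithm.* Repeat the following $a+4$ times: sample from $M$ with a fresh order, and add the result to $\mathcal P$. Stop early if $M$ is reported empty. Then test every pivot using Lemma 8, and accept if one passes. There are $O(a^2)$ emptiness tests and $O(a)$ verifications, so the total cost is $\widetilde O(w\sqrt n)$.

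*Correctness.* If there is no winner, the algorithm accepts with probability at most $(a+4)/n$.

Suppose there is a winner. By (9) and Markov's inequality, $Z_r\le Z$ with probability at least $9/10$. Fix such an $r$. The real process can be coupled with one whose tests never err, so that they differ with probability $O(a^2/n)$. We analyze the error-free process.

In a tournament on $m\ge1$ vertices, a uniformly random vertex is beaten by $(m-1)/2$ vertices on average. So each round at least halves the expected size of $M$. After $a+4$ rounds, $M$ is nonempty with probability at most $2^a2^{-(a+4)}=1/16$.

The winner starts in $M$ and stays there until it is chosen as a pivot. So if $M$ ends empty, the winner is a pivot and is accepted. The total error is at most $1/10+1/16+o(1)<1/3$. ∎

## 7. Conclusion

**Proof of Theorem 1.** Use Choice I, where $w=2^{O((\log\log n)^2)}$, and apply Propositions 6 and 11. ∎

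**Proof of Theorem 2.** Use Choice II, where $w=\mathrm{polylog}(n)$, and apply Propositions 6 and 9. ∎

Together with the known upper bounds, these theorems determine the optimal exponents of $Q_E$ against $Q$ and against $R_0$: they are 4 and 2.

Three questions remain open.

1. Can the loss in Theorem 1 be made polylogarithmic?
2. Can the equations of Lemma 3, which we chose at random, be constructed explicitly?
3. Does the quartic gap hold for zero-error quantum algorithms, which may answer "don't know" with probability $1/2$? Lemma 4 does not apply to them, because such an algorithm might always give that answer on the stitched register.
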